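\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}

\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{\Alph{theo}}
\newtheorem{coro}[theo]{Corollary}
\numberwithin{equation}{section}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}
\newtheorem{prob}[theo]{Problem}

\DeclareMathOperator{\Sl}{SL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\dist}{dist}
\def\Z{\mathbb Z}
\def\sG{\mathsf G}
\def\sK{\mathsf K}
\def\sP{\mathsf P}
\def\cH{\mathcal H}
\def\one{\mathbf 1_e}
\def\ve{\varepsilon}
\def\vf{\varphi}

\begin{document}

\title[Geometric compactifications as Martin compactifications]{Geometric compactifications as Martin compactifications of random walks}
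\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the maximal Satake compactification of a symmetric space is the Martin compactification of a symmetric random walk on any irreducible lattice. We obtain a corresponding result for Roller compactifications of cube complexes. In contrast, Thurston's compactification in genus at least three is not the Martin compactification of any random walk on the mapping class group.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

An irreducible transient random walk $\mu$ on a countable group $\Gamma$ has a Green function and a Martin kernel,
\[
G=\sum_{n\ge0}\mu^{*n}\quad\text{and}\quad K(x,g)=G(x^{-1}g)/G(g).
\]
Its \emph{Martin compactification} is the smallest compactification of $\Gamma$ to which all functions $K(x,\cdot)$ extend continuously. Geometry is another source of compactifications: if $\Gamma$ acts properly on a space $X$ with origin $o$, then a compactification of $X$ \emph{induces} one of $\Gamma$, by adding the limit points of $\Gamma o$. We ask which of the classical geometric compactifications are Martin compactifications.

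Much is known in the presence of hyperbolicity. Finitely supported walks on hyperbolic groups give the Gromov compactification \cite{An}, and the case of groups hyperbolic relative to virtually abelian subgroups is settled in \cite{DGGP}. Ballmann, Nandi, and Polymerakis \cite{BNP} realize the limit sets of many discrete groups in negative curvature as Martin boundaries of symmetric random walks. Their method, which goes back to \cite{Fu2,LS,BL}, is to discretize a diffusion whose Martin boundary is known from Ancona's inequality.

Our results concern situations in which such a diffusion is not at hand. Let $\sG$ be a connected semisimple Lie group with finite center and without compact factors, and let $X=\sG/\sK$ be its symmetric space. The maximal Satake compactification $\bar X$, also called the Furstenberg compactification, contains the Furstenberg boundary $\sG/\sP$ as its unique closed orbit.

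\begin{theo}\label{lattice}
Every irreducible lattice $\Gamma\subseteq\sG$ carries a symmetric probability measure $\mu$ of full support with the following properties.
\begin{enumerate}
\item The Martin compactification of $\mu$ is the one induced by $\bar X$, and the Martin boundary is all of $\bar X\setminus X$.
\item Every positive $\mu$-harmonic function is the Poisson integral of a positive measure on $\sG/\sP$. The exit measure of the walk is the $\sK$-invariant probability measure on $\sG/\sP$.
\end{enumerate}
\end{theo}

This is a topological counterpart of Furstenberg's discretization theorem \cite{Fu2}, which concerns bounded harmonic functions. In rank one, the first assertion is covered by \cite{BL,BNP}. In higher rank, the Martin compactification of Brownian motion is strictly larger than $\bar X$, and there are positive harmonic functions on $X$ which are not Poisson integrals. For the Laplacian, $\bar X$ occurs only at the bottom of the spectrum \cite{GJT}. We do not know of an earlier determination of the Martin boundary of any random walk on $\Sl(n,\Z)$ for $n\ge3$.

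The next result is about CAT(0) cube complexes, with the edge metric $d$ on their vertex sets. Two disjoint hyperplanes are \emph{strongly separated} if no hyperplane crosses both of them.

\begin{theo}\label{cube}
Let $\Gamma$ act properly and cocompactly on a CAT(0) cube complex $X$, and assume that $\Gamma$ is not virtually cyclic. Suppose that some $f\in\Gamma$ maps a half-space properly into itself, such that the two bounding hyperplanes are strongly separated. Let $o$ be a vertex and $\delta$ be the growth rate of $\Gamma o$. Then $\Gamma$ carries a symmetric probability measure of full support such that, for all $x\in\Gamma$,
\[
K(x,g)\,e^{\delta(d(xo,go)-d(o,go))}\to1\quad\text{as } g\to\infty.
\]
If $\Gamma$ is transitive on vertices, then the Martin compactification is the one induced by the Roller compactification of $X$.
\end{theo}

An element $f$ as above exists if $X$ is irreducible and essential \cite{CS}. For right-angled Artin groups, we get a complete answer.

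\begin{coro}\label{raag}
The Roller compactification of a nontrivial finitely generated right-angled Artin group is the Martin compactification of a symmetric random walk if and only if the center of the group is trivial.
\end{coro}

Other standard compactifications never occur. In the following, we make no symmetry or moment assumption.

\begin{theo}\label{never}
In each of the following cases, the induced compactification of $\Gamma$ is not the Martin compactification of any irreducible random walk.
\begin{enumerate}
\item $\Gamma$ is the mapping class group of a closed oriented surface of genus at least three, and Teichm\"uller space carries Thurston's compactification.
\item $\Gamma$ acts properly on a proper CAT(0) space with its visual compactification, and some element of positive translation length commutes with a non-abelian free subgroup.
\end{enumerate}
\end{theo}

For example, for $\Sl(n,\Z)$ with $n\ge4$, the maximal Satake compactification is a Martin compactification, while the visual one is not.

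Theorems \ref{lattice} and \ref{cube} come from one general criterion. In Definition \ref{adm}, we call a positive symmetric function $F$ on $\Gamma$ \emph{admissible} if, roughly speaking, the intervals defined by $F$ grow no faster than the total mass of $F$, and change little when their endpoints move.

\begin{theo}\label{main}
If $F$ is an admissible kernel on a countable group $\Gamma$, then $\Gamma$ carries a transient symmetric probability measure of full support such that, for all $x\in\Gamma$,
\[
K(x,g)\,\frac{F(g)}{F(x^{-1}g)}\to1\quad\text{as } g\to\infty.
\]
Hence its Martin compactification is the smallest compactification to which all functions $g\mapsto F(x^{-1}g)/F(g)$ extend continuously.
\end{theo}

The proof uses neither a diffusion nor Ancona's inequality. We write down the Green function first, as a sum of slowly varying multiples of $F$, and recover $\mu$ from its convolution inverse. The difficulty is to keep $\mu$ non-negative while its total mass increases to one. Weights which dominate their own convolution square are classical in renewal theory \cite{CNW}. Constructions of measures on groups, one scale after the other, were used by Connell and Muchnik to prescribe a stationary measure \cite{CM}, and by Gou\"ezel to obtain pathological Martin boundaries \cite{Go}.

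Our construction gives no moment bounds, so the following remains open.

\begin{prob}
Can the measures in Theorems \ref{lattice} and \ref{cube} be chosen with finite first moment?
\end{prob}

\subsection*{Structure of the article}
Section \ref{secadm} introduces admissible kernels, and Section \ref{secwalk} contains the proof of Theorem \ref{main}. Lattices and cube complexes are treated in Sections \ref{seclat} and \ref{seccube}. The proof of Theorem \ref{never} in Section \ref{secnever} is independent of the rest.

\subsection*{Conventions}
Convolution is given by $(u*v)(g)=\sum_yu(y)v(y^{-1}g)$, and $\one$ is its unit. A function $u$ is \emph{symmetric} if $u(g^{-1})=u(g)$. A \emph{length function} is a symmetric subadditive function $\ell\colon\Gamma\to[0,\infty)$ with finite sublevel sets. The letters $c,C$ denote positive constants which may change from line to line. For the representation and convergence theorems of Martin boundary theory, we refer to \cite[Section 24]{Wo}.

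\section{Admissible kernels}\label{secadm}

For a symmetric function $F\colon\Gamma\to(0,\infty)$, set
\[
W(p,y,q)=\frac{F(p^{-1}y)F(y^{-1}q)}{F(p^{-1}q)}.
\]
If $F$ decays exponentially with a distance, then $W(p,\cdot,q)$ is a weighted version of the indicator function of the interval between $p$ and $q$.

\begin{dfn}\label{adm}
We say that $F$ is an \emph{admissible kernel} if there are a length function $\ell$ and constants $r,c,C>0$ such that
\begin{enumerate}[label=(A\arabic*)]
\item\label{a1} $\sum_{\ell(y)\le T}W(e,y,g)\le CT^r$ for all $g\in\Gamma$ and $T\ge1$;
\item\label{a2} $cT^r\le\sum_{\ell(y)\le T}F(y)\le CT^r$ for all large $T$;
\item\label{a3} for each $x\in\Gamma$, the two sums
\[
\sum_{\ell(y)\le T}|W(x,y,g)-W(e,y,g)|,\qquad
\sum_{\ell(y)\le T}|W(e,y,gx)-W(e,y,g)|
\]
are $o(T^r)$ as $T\to\infty$, uniformly in $g\in\Gamma$.
\end{enumerate}
\end{dfn}

By \ref{a1} and symmetry, $F(xgx')/F(g)$ lies between positive constants which depend only on $x$ and $x'$. In particular, both summands in \ref{a3} are at most $C_xW(e,y,g)$.

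\begin{rem}\label{product}
If $F_1,F_2$ are admissible on $\Gamma_1,\Gamma_2$, then $F_1(g_1)F_2(g_2)$ is admissible on $\Gamma_1\times\Gamma_2$, with $\ell=\max\{\ell_1,\ell_2\}$ and $r=r_1+r_2$. Indeed, $W=W_1W_2$, and the sublevel sets of $\ell$ are products.
\end{rem}

In this section and the next, $F$ is admissible. For $T\ge1$, define
\[
\chi_T=(1+\ell/T)^{-r-1}\quad\text{and}\quad H_T=T^{-r}\chi_TF.
\]
Note that
\begin{equation}\label{slow}
\frac{\chi_T(xgx')}{\chi_T(g)}=\Big(\frac{T+\ell(g)}{T+\ell(xgx')}\Big)^{r+1}\to1\quad\text{as } T+\ell(g)\to\infty,
\end{equation}
for fixed $x,x'$. If $a\ge0$ satisfies $\sum_{\ell(y)\le t}a(y)\le\ve(t)t^r$ for $t\ge1$, then summation over dyadic shells gives
\begin{equation}\label{dyadic}
T^{-r}\sum_y\chi_T(y)a(y)\le2^{r+1}\sum_{j\ge0}2^{-j}\ve(2^jT).
\end{equation}

\begin{lem}\label{weights}
There is $C_1\ge1$ such that, for all $T\ge1$,
\[
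H_T*F\le C_1F,\qquad F*H_T\le C_1F,\qquad H_T*H_T\le C_1H_T.
\]
Moreover, $H_T$ is summable, and $\sum_yH_T(y)\ge1/C_1$ for all large $T$.
\end{lem}

\begin{proof}
The first inequality follows from \ref{a1} and \eqref{dyadic}, and the second from the first by symmetry. One of $\ell(y)$ and $\ell(y^{-1}g)$ is at least $\ell(g)/2$. Hence
\[
\chi_T(y)\chi_T(y^{-1}g)\le2^{r+1}\chi_T(g)\big(\chi_T(y)+\chi_T(y^{-1}g)\big),
\]
so that $H_T*H_T\le2^{r+1}T^{-r}\chi_T\cdot(H_T*F+F*H_T)$. This gives the third inequality. The last assertion follows from \ref{a2} and \eqref{dyadic}.
\end{proof}

Call a function $u$ \emph{tame} if $|u|\le CH_1$ for some $C$. Finitely supported functions and all $H_T$ are tame. By Lemma \ref{weights}, tame functions form a subalgebra of $\ell^1(\Gamma)$. Convolution products of tame functions and at most one factor of order $O(F)$ converge absolutely, and are therefore associative.

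Call a family $(\vf_T)$ of functions on $\Gamma$ \emph{slow} if it is uniformly bounded for large $T$ and $\sup_g|\vf_T(xgx')-\vf_T(g)|\to0$ as $T\to\infty$, for all $x,x'$. From now on, $o(\cdot)$ refers to $T\to\infty$ and is uniform on $\Gamma$.

\begin{lem}\label{commute}
If $u,v$ are tame and $(\vf_T)$ is slow, then
\begin{align*}
u*H_T*v&=T^{-r}\chi_T\cdot(u*F*v)+o(H_T),\\
u*(\vf_TF)*v&=\vf_T\cdot(u*F*v)+o(F).
\end{align*}
\end{lem}

\begin{proof}
For finitely supported $u,v$, this follows from \eqref{slow}, the definition of slowness, and the bounds on $F(xgx')/F(g)$.

For $R\ge1$, let $t_R$ be the restriction of $H_1$ to $\{\ell>R\}$. On this set, $H_R\ge R(2\ell)^{-r-1}F$. Therefore $t_R\le2^{r+1}R^{-1}H_R$, and hence
\[
t_R*F\le CR^{-1}F.
\]
We claim that also $t_R*H_T\le CR^{-1}H_T$ for all $T\ge R$. For $\ell(x)\le T$, we have $\chi_T(x^{-1}g)\le2^{r+1}\chi_T(g)$. The contribution of such $x$ to $\sum_xt_R(x)H_T(x^{-1}g)$ is thus controlled by the estimate for $t_R*F$. The remaining contribution is
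\[
t_T*H_T\le2^{r+1}T^{-1}H_T*H_T\le CT^{-1}H_T.
\]
This proves the claim. By symmetry, both estimates also hold with $t_R$ on the right.

Taking $R=1$, we see that $|u|*H_T$ and $H_T*|v|$ are $O(H_T)$, uniformly in $T$. Consequently, truncating $u$ and $v$ to $\{\ell\le R\}$ changes the terms in the two asserted formulas by $O(H_T/R)$ and $O(F/R)$, respectively. Now let $T\to\infty$ and then $R\to\infty$.
\end{proof}

The next lemma is the only place where \ref{a3} is used.

\begin{lem}\label{potential}
If $u$ is tame, then $\vf_T=(H_T*u*F)/F$ is slow.
\end{lem}

\begin{proof}
The function $w=(u*F)/F$ is bounded, and
\[
\vf_T(x^{-1}g)=T^{-r}\sum_y\chi_T(x^{-1}y)\,w(y^{-1}g)\,W(x,y,g).
\]
In particular, $\vf_T$ is uniformly bounded. By \eqref{slow}, we may replace $\chi_T(x^{-1}y)$ by $\chi_T(y)$ at the cost of an error $o(1)$. By \ref{a3} and \eqref{dyadic}, we may then replace $W(x,y,g)$ by $W(e,y,g)$. Thus $\vf_T(x^{-1}g)=\vf_T(g)+o(1)$.

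For the other side, write $H_T*u=b_TH_T$, where $b_T$ is uniformly bounded by the proof of Lemma \ref{commute}. Then
\[
\vf_T(gx)=T^{-r}\sum_y\chi_T(y)\,b_T(y)\,W(e,y,gx),
\]
and \ref{a3} and \eqref{dyadic} give $\vf_T(gx)=\vf_T(g)+o(1)$.
\end{proof}

\section{Random walks with prescribed Martin kernels}\label{secwalk}

\begin{dfn}
A \emph{stage} is a triple $(\mu,G,\omega)$, where $0<\omega\le1$ and $\mu\ge0$ and $G\ge\one$ are symmetric tame functions, such that $A=\one-\mu$ satisfies
\[
A*G=G*A=\one\quad\text{and}\quad A*F*A\ge\omega F.
\]
\end{dfn}

For example, $(0,\one,1)$ is a stage. For any stage,
\begin{equation}\label{super}
F-\mu*F=(A*F*A)*G\ge\omega F.
\end{equation}
In the following proposition, it is essential that the constants do not depend on the stage, and that the loss in $\omega$ is of order $\eta\omega$ rather than $\eta$.

\begin{prop}\label{step}
There are constants $c_2,C_2>0$ with the following property. Let $(\mu,G,\omega)$ be a stage and $\eta=c_2\omega$. Then, for all sufficiently large $T$, there is a function $\nu$ with $0<\nu\le10\eta H_T$ such that
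\[
\big(\mu+\nu,\;G+\eta H_T,\;(1-C_2\eta)\omega\big)
\]
is a stage.
\end{prop}

\begin{proof}
Set $C_2=4C_1+96C_1^2+1$ and $c_2=\min\{1/(216C_1),1/(2C_2)\}$. Write $H=H_T$ and $B=A*F*A$. By \eqref{super} and symmetry, $|A|*F$ and $F*|A|$ are at most $2F$. Hence Lemma \ref{commute} gives, for large $T$,
\begin{equation}\label{aha}
|A|*H\le3H,\qquad H*|A|\le3H,\qquad A*H*A\ge\tfrac34\omega H.
\end{equation}

\emph{The inverse.} Define
\[
U=\sum_{n\ge1}(-1)^{n-1}\eta^nH*(A*H)^{*(n-1)}\quad\text{and}\quad\nu=A*U*A.
\]
By \eqref{aha} and Lemma \ref{weights}, the $n$-th term is bounded in absolute value by $\eta(3C_1\eta)^{n-1}H$. Thus the series converges, and
\begin{equation}\label{uerr}
|U-\eta H|\le6C_1\eta^2H.
\end{equation}
Each term is a palindrome in symmetric functions, so $U$ and $\nu$ are symmetric. Since $U=\eta H-\eta H*A*U$, we get
\[
(G+\eta H)*(A-\nu)=\one+(\eta H-U-\eta H*A*U)*A=\one.
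\]
By symmetry, the product in the reverse order is $\one$ as well.

\emph{Positivity.} By \eqref{aha} and \eqref{uerr},
\[
|\nu-\eta A*H*A|\le54C_1\eta^2H\le\tfrac14\eta\omega H.
\]
Therefore $\frac12\eta\omega H\le\nu\le10\eta H$.

\emph{The new value of $\omega$.} Write $H*A*F=\vf_TF$. Then $|\vf_T|\le2C_1$, and $(\vf_T)$ is slow by Lemma \ref{potential}. From \eqref{uerr}, Lemma \ref{commute}, and $B\ge0$, we obtain
\begin{align*}
\nu*F*A&\le\eta\,A*(\vf_TF)*A+6C_1\eta^2\,|A|*H*|A|*F*|A|\\
&\le2C_1\eta B+48C_1^2\eta^2F+o(F).
\end{align*}
The same bound holds for $A*F*\nu$, by symmetry. Since $\nu*F*\nu\ge0$ and $\eta\le\omega$, we conclude that
\begin{align*}
(A-\nu)*F*(A-\nu)&\ge(1-4C_1\eta)B-96C_1^2\eta^2F-o(F)\\
&\ge(1-C_2\eta)\,\omega F,
\end{align*}
as soon as $T$ is so large that the error $o(F)$ is at most $\eta\omega F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
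Starting from $(0,\one,1)$, apply Proposition \ref{step} repeatedly, with sufficiently large $T_k\ge2^k$. We obtain stages $(\mu_k,G_k,\omega_k)$, $k\ge0$, with
\[
\eta_k=c_2\omega_k,\qquad G_{k+1}=G_k+\eta_kH_{T_k},\qquad\omega_{k+1}=(1-C_2\eta_k)\omega_k.
\]
If $\sum\eta_k$ were finite, then $\omega_k$ would have a positive limit, and so would $\eta_k$. This is absurd. Hence $\sum\eta_k=\infty$, and $\|G_k\|_1\to\infty$ by Lemma \ref{weights}.

Summing the identity $(\one-\mu_k)*G_k=\one$ over $\Gamma$ gives
\[
\|\mu_k\|_1=1-1/\|G_k\|_1<1.
\]
Therefore $G_k=\sum_n\mu_k^{*n}$, and the $\mu_k$ increase to a symmetric probability measure $\mu$ of full support. By monotone convergence, its Green function is
\[
G=\one+\psi F,\quad\text{where}\quad\psi=\sum_k\eta_kT_k^{-r}\chi_{T_k}<\infty.
\]
Thus $\mu$ is transient. By \eqref{slow}, $\chi_T(x^{-1}g)/\chi_T(g)\to1$ as $g\to\infty$, uniformly in $T$. Hence $\psi(x^{-1}g)/\psi(g)\to1$, which is the assertion.
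\end{proof}

The freedom in the choice of the $T_k$ gives some control over harmonicity. Call $Z\subseteq\Gamma$ \emph{thin} if $\sum_{\ell(y)\le T}W(e,y,g)=o(T^r)$, uniformly in $g\in Z$.

\begin{prop}\label{thin}
Given thin sets $Z_0\subseteq Z_1\subseteq\cdots$, the measure in Theorem \ref{main} can be chosen such that $K(\cdot,\zeta)$ is not harmonic for any Martin boundary point $\zeta$ in the closure of one of the $Z_j$.
\end{prop}

\begin{proof}
By \eqref{dyadic}, we can choose $T_k$ so large that $10\eta_kH_{T_k}*F\le2^{-k-2}\omega_kF$ on $Z_k$. Since the $\omega_k$ decrease, \eqref{super} gives
\[
\mu*F\le\mu_j*F+\sum_{k\ge j}10\eta_kH_{T_k}*F\le(1-\omega_j/2)F\quad\text{on } Z_j.
\]
Divide by $F(g)$ and let $g\to\zeta$ in $Z_j$. By Fatou's lemma,
\[
\sum_x\mu(x)K(x,\zeta)\le1-\omega_j/2<K(e,\zeta).\qedhere
\]
\end{proof}

\section{Lattices in semisimple groups}\label{seclat}

\subsection{The kernel}
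Let $\sG$ and $\Gamma$ be as in Theorem \ref{lattice}. Fix an Iwasawa decomposition $\mathfrak g=\mathfrak k\oplus\mathfrak a\oplus\mathfrak n$, with simple roots $\alpha_1,\dots,\alpha_r$ and closed Weyl chamber $\mathfrak a^+$. Let $2\rho$ be the sum of the positive roots with multiplicities, and let $\kappa\colon\sG\to\mathfrak a^+$ be the Cartan projection.

Let $(\tau,V)$ be the subrepresentation of $\Lambda^{\dim\mathfrak n}\mathfrak g$ generated by the line $\Lambda^{\dim\mathfrak n}\mathfrak n$, with the inner product given by the Cartan involution $\theta$. It is absolutely irreducible, and $\tau(g)^*=\tau(\theta g)^{-1}$. Its highest restricted weight is $2\rho$, with weight space the above line. Let $v_0$ be a unit vector in this line. The Killing form induces a non-zero invariant bilinear form on $V$, so $\tau$ is self-dual. With $\|\cdot\|$ the Hilbert-Schmidt norm, set
\[
F(g)=\|\tau(g)\|^{-1}\quad\text{and}\quad\ell(g)=\log\|\tau(g)\|_{\rm op}=2\rho(\kappa(g)).
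\]
Both are symmetric, $\ell$ is a length function on $\Gamma$, and $F$ is comparable to $e^{-\ell}$.

For $\xi=k\sP$ with $k\in\sK$, let $v_\xi=\pm\tau(k)v_0$. The Poisson kernel of $X$ is
\[
P(y,\xi)=|\tau(y)^{-1}v_\xi|^{-1}.
\]
By the Cartan decomposition, $\tau(g)$ maps some unit vector to $e^{\ell(g)}v_{\xi}$, for a suitable $\xi=\xi(g)$. Thus $\|\tau(y^{-1}g)\|\ge e^{\ell(g)}/P(y,\xi)$, and
\begin{equation}\label{wp}
W(e,y,g)\le Ce^{-\ell(y)}P(y,\xi(g)).
\end{equation}

\begin{lem}\label{count}
Let $s\in\{3/4,1\}$, let $\Omega\subseteq\mathfrak a^+$, and let $\Omega'$ be its $1$-neighborhood in $\mathfrak a$. Then, for all $g\in\Gamma$,
\[
\sum_{y\in\Gamma,\ \kappa(y)\in\Omega}W(e,y,g)^s\le C\vol(\Omega').
\]
\end{lem}

\begin{proof}
Let $I_s(y)=\int P(y,\xi)^sd\xi$, with the $\sK$-invariant probability measure $d\xi$. This is the spherical function with parameter $(2s-1)\rho$. By Weyl invariance, $I_s=I_{1-s}$; see \cite[Chapter IV]{He}. In particular, $I_1=1$. For $a\in\exp\mathfrak a^+$, we have $|\tau(a)v_\xi|\ge e^{\ell(a)}|\langle v_\xi,v_0\rangle|$. Therefore
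\[
I_{3/4}(y)=I_{1/4}(y)\le e^{-\ell(y)/4}\int|\langle v_\xi,v_0\rangle|^{-1/4}d\xi.
\]
In Bruhat coordinates, the last integral is $\int_{\bar N}e^{-\frac32\rho(H(\bar n))}d\bar n$, with $H$ the Iwasawa projection. This is Harish-Chandra's $c$-function at the strictly dominant parameter $\rho/2$, and is finite \cite[Chapter IV, Section 6]{He}. Thus $I_s\le Ce^{-(1-s)\ell}$ in both cases.

The right side of \eqref{wp} changes by a bounded factor if $y$ is multiplied on the right by an element of a small neighborhood of $e$ in $\sG$. Since $\Gamma$ is discrete, the sum in question is at most
\[
C\int_{\kappa(y)\in\Omega'}e^{-s\ell(y)}P(y,\xi(g))^sdy
=C\int_{\kappa(y)\in\Omega'}e^{-s\ell}I_s\,dy
\le C\int_{\kappa(y)\in\Omega'}e^{-\ell}dy.
\]
The density of Haar measure in Cartan coordinates is at most $Ce^{\ell}$.
\end{proof}

\begin{prop}\label{latadm}
The kernel $F$ is admissible on $\Gamma$, with $r$ the rank of $X$. The sets $Z_j=\{g\in\Gamma\mid\min_i\alpha_i(\kappa(g))\le j\}$ are thin.
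\end{prop}

\begin{proof}
Lemma \ref{count} with $s=1$ gives \ref{a1}. The same comparison of sums and integrals gives the upper bound in \ref{a2}.

For the lower bound, we use mixing, as in \cite{EM}. Let $O$ be a small symmetric neighborhood of $e$ in $\sG$. Since $\Gamma$ is irreducible, the Howe-Moore theorem \cite[Chapter 2]{Zi} gives $\sum_{y\in\Gamma}\vol(Og\cap yO)\ge c$ for all $g$ outside a compact set. Integrate this against $e^{-\ell(g)}dg$ over $\{\ell\le T\}$. The summand for $y$ is supported in $OyO$ and has integral $\vol(O)^2$ with respect to $dg$. The Haar density is at least $ce^\ell$ where all $\alpha_i\ge1$. Hence $\sum_{\ell(y)\le T+C}e^{-\ell(y)}\ge cT^r$ for large $T$.

To prove \ref{a3}, fix $x\in\Gamma$, $0<\ve<1$, and $R\ge1$. Write $W=W(e,y,g)$, and divide the $y$ with $\ell(y)\le T$ into three classes.

(i) \emph{$W<\ve$.} By Lemma \ref{count} with $s=3/4$, the sum of $W$ over this class is at most $C\ve^{1/4}T^r$.

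Before turning to the other classes, recall that every dominant weight is non-negative on $\kappa(y)+\kappa(y^{-1}g)-\kappa(g)$. The strictly dominant weight $2\rho$ takes the value $-\log W+O(1)$ there. Therefore
\begin{equation}\label{additive}
|\kappa(y)+\kappa(y^{-1}g)-\kappa(g)|\le C_\ve\quad\text{if } W\ge\ve.
\end{equation}

(ii) \emph{$W\ge\ve$, and $\alpha_i(\kappa(y))\le R$ or $\alpha_i(\kappa(y^{-1}g))\le R$ for some $i$.} By \eqref{additive}, $\alpha_i(\kappa(y))$ is within $R+C_\ve$ of $0$ or of $\alpha_i(\kappa(g))$. Thus $\kappa(y)$ lies in one of $2r$ slabs of bounded width. By Lemma \ref{count}, the sum of $W$ over this class is at most $C_{\ve,R}T^{r-1}$.

(iii) \emph{The remaining $y$.} The operators $B_1=F(y)\tau(y)$ and $B_2=F(y^{-1}g)\tau(y^{-1}g)$ are within $Ce^{-R}$ of operators $E_1$ and $E_2$ of rank one and norm one. Their product $B_1B_2$ is a multiple of $\tau(g)$, has norm $W\ge\ve$, and is within $Ce^{-R}$ of $E_1E_2$. For large $R$, the latter therefore has rank one, with the image of $E_1$ and the kernel of $E_2$. For an operator $E$ of rank one, $\|\tau(x)^{-1}E\|/\|E\|$ depends only on its image, and $\|E\tau(x)\|/\|E\|$ only on its kernel. It follows that
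\[
\frac{W(x,y,g)}{W}=\frac{F(x^{-1}y)/F(y)}{F(x^{-1}g)/F(g)}
\quad\text{and}\quad
\frac{W(e,y,gx)}{W}=\frac{F(y^{-1}gx)/F(y^{-1}g)}{F(gx)/F(g)}
\]
are both within $C_xe^{-R}/\ve$ of $1$.

Altogether, the sums in \ref{a3} are at most
\[
C_x\big(\ve^{1/4}+C_{\ve,R}/T+e^{-R}/\ve\big)T^r.
\]
Letting $T\to\infty$, $R\to\infty$, and $\ve\to0$, in this order, we get \ref{a3}.

Finally, if $g\in Z_j$ and $R\ge j+C_\ve$, then class (iii) is empty by \eqref{additive}. Hence $Z_j$ is thin.
\end{proof}

\subsection{The compactification}
Since $2\rho$ is regular, $\bar X$ is the closure of the image of the embedding
\[
g\sK\mapsto S_g=\tau(g)\tau(g)^*/\|\tau(g)\|^2
\]
in the space of symmetric endomorphisms of $V$; see \cite{Sa} and \cite[Chapter IV]{GJT}. Its points of rank one form the orbit $\sG/\sP$.

\begin{proof}[Proof of Theorem \ref{lattice}]
Choose $\mu$ by Theorem \ref{main} and Propositions \ref{thin} and \ref{latadm}. We have $F(x^{-1}g)/F(g)=k(x,S_g)$, where
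\[
k(x,S)=\tr\big(\tau(\theta x)\tau(\theta x)^*S\big)^{-1/2}
\]
is continuous in $S\in\bar X$. To prove (1), we show that the functions $k(x,\cdot)$, $x\in\Gamma$, separate the points of $\bar X$, and that $\Gamma o$ accumulates at every point of $\bar X\setminus X$.

Suppose that $k(x,S)=k(x,S')$ for all $x\in\Gamma$. By the Borel density theorem \cite[Chapter 3]{Zi}, $S-S'$ is then orthogonal to $\tau(g)\tau(g)^*$ for all $g\in\sG$. It also lies in the linear span of these operators. Hence $S=S'$.

By the Cartan decomposition, every $\sG$-orbit in $\bar X\setminus X$ contains a point $\zeta=\lim_{t\to\infty}a_to$, where $a_t=\exp(tY)$ and $0\ne Y\in\mathfrak a^+$. By Moore's ergodicity theorem \cite[Chapter 2]{Zi}, for almost every $g\in\sG$ there are $t_n\to\infty$ and $u_n\to e$ such that $\gamma_n=ga_{t_n}u_n\in\Gamma$. Then $\gamma_no\to g\zeta$. Since the set of limit points of $\Gamma o$ is closed, it contains $\sG\zeta$. This proves (1).

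If $\gamma_no$ converges to a point $S$ of rank at least two, then $\min_i\alpha_i(\kappa(\gamma_n))$ is bounded. Thus $S$ lies in the closure of some $Z_j$, and $k(\cdot,S)$ is not $\mu$-harmonic. Hence the minimal Martin boundary is contained in $\sG/\sP$, where $k=P$. The first part of (2) now follows from the Martin representation.

The exit measure $\sigma$ satisfies $\gamma_*\sigma=P(\gamma,\cdot)\sigma$ for $\gamma\in\Gamma$. Its Poisson integral is therefore a $\Gamma$-invariant positive harmonic function on $X$. This function is constant because $\Gamma\backslash X$ has finite volume. Since the Poisson transform is injective on measures \cite{Fu1}, $\sigma$ is the $\sK$-invariant probability measure.
\end{proof}

\section{Cube complexes}\label{seccube}

Let $X$, $\Gamma$, $f$, and $\delta$ be as in Theorem \ref{cube}, and let $D=\dim X$. Write $|g|=d(o,go)$ and $F(g)=e^{-\delta|g|}$. Denote by $\cH(p,q)$ the set of hyperplanes separating vertices $p$ and $q$. It has $d(p,q)$ elements, and a geodesic from $p$ to $q$ crosses each of them once.

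The mass of $F$ grows linearly with $|g|$, whereas intervals may grow like $|g|^D$. To verify admissibility, we therefore use a length function which penalizes long passages through product regions.

\subsection{A length function}
Suppose that a geodesic crosses hyperplanes $k,h_1,h_2,h_3,k'$ in this order, where the $h_i$ are pairwise strongly separated. If $k$ crossed $h_2$, then it would also cross $h_1$. The same applies to $k'$ and $h_3$. Hence
\begin{equation}\label{sep}
\text{$h_2$ separates $k$ from $k'$.}
\end{equation}
Call two hyperplanes \emph{remote} if they are separated by three pairwise strongly separated hyperplanes. A \emph{cluster} is a set of hyperplanes without a remote pair. For a finite set $\cH$ of hyperplanes, let
\[
L(\cH)=\max\sum_i|P_i|^{2D},
\]
where the maximum is taken over all partitions of $\cH$ into clusters $P_i$. Then $L(\cH)\ge|\cH|$, and $L$ is monotone under inclusion. Subsets of clusters are clusters, so $L^{1/2D}$ is subadditive under unions by Minkowski's inequality. Hence
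\[
\ell(g)=L(g)^{1/2D},\quad\text{where}\quad L(g)=L(\cH(o,go)),
\]
is a length function on $\Gamma$. We will take $r=2D$, so that $\ell^r=L$.

\begin{lem}\label{mass}
For all large $t$, we have $ct\le\sum_{L(y)\le t}F(y)\le Ct$.
\end{lem}

\begin{proof}
An isometry which skewers a pair of strongly separated hyperplanes is strongly contracting for the edge metric \cite{Ge}. We use two results of Yang on proper cocompact actions of non-elementary groups with such an element \cite[Theorems B and C]{Ya}. First, the growth is purely exponential. That is, for some $\Delta$, the number of $y$ with $n\le|y|\le n+\Delta$ is comparable to $e^{\delta n}$. Thus $\sum_{|y|\le t}F(y)$ is comparable to $t$, which gives the upper bound.

Second, there is $\epsilon$ such that, for every $N$, the following set has growth rate less than $\delta$: the set of $u$ for which some geodesic from $o$ to $uo$ does not pass within $\epsilon$ of both $ho$ and $hf^No$, for any $h\in\Gamma$. The $f$-translates of the hyperplane in the hypothesis are nested and pairwise strongly separated. A geodesic passing within $\epsilon$ of $o$ and $f^No$ crosses at least $N-C$ of them. Hence, for each $b$, the set
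\[
V_b=\{u\mid\cH(o,uo)\text{ has no $b$ pairwise strongly separated members}\}
\]
has growth rate less than $\delta$.

For $y$ with $|y|=n$, fix a geodesic from $o$ to $yo$. For $1\le i\le n$, let $s_i(y)$ be the maximal length of a subsegment which contains the $i$-th edge and does not cross seven pairwise strongly separated hyperplanes. By \eqref{sep}, two hyperplanes are remote if the geodesic crosses five pairwise strongly separated ones between them. A cluster in $\cH(o,yo)$ containing the $i$-th hyperplane therefore has at most $2s_i(y)$ members, and
\[
L(y)\le\sum_{i=1}^n(2s_i(y))^{2D-1}.
\]
Suppose that $s_i(y)\ge s$. By cocompactness, $y=y_1uy_2$ with $u\in V_b$, for a fixed $b$. Up to bounded errors, $|u|=s/2$, the three lengths add up to $n$, and $|y_1|$ equals $i$ or $i-s/2$. The number of such $y$ is at most $Ce^{\delta n-cs}$. It follows that
\[
\sum_{|y|=n}F(y)L(y)\le Cn,\quad\text{and hence}\quad\sum_{|y|\le t}F(y)L(y)\le Ct^2.
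\]
By Markov's inequality, at least half of $\sum_{|y|\le t}F(y)$ comes from elements with $L(y)\le C't$. This gives the lower bound.
\end{proof}

\subsection{Intervals}

\begin{prop}\label{cubeadm}
The kernel $F$ is admissible.
\end{prop}

\begin{proof}
Lemma \ref{mass} is \ref{a2}. Fix $g\in\Gamma$, and write $t=T^{2D}$. For $y\in\Gamma$, let $m$ be the median of $o,yo,go$. Then
\[
\cH(o,m)=\cH(o,yo)\cap\cH(o,go)\quad\text{and}\quad W(e,y,g)=e^{-2\delta d(yo,m)}.
\]
By cocompactness, $\sum_ye^{-2\delta d(yo,m)}\le C$ for every vertex $m$. It therefore suffices to count the vertices $m$ with $\cH(o,m)\subseteq\cH(o,go)$ and $L(\cH(o,m))\le t$.

Order $\cH(o,go)$ along a geodesic from $o$ to $go$. Cut it into consecutive clusters $P_1,\dots,P_J$, choosing each in turn as long as possible. For $i<J$, the set $P_i\cup P_{i+1}$ contains a remote pair, and hence three pairwise strongly separated hyperplanes. By \eqref{sep}, each member of $P_i$ separates $o$ from each member of $P_j$ if $j\ge i+3$.

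For $m$ as above, let $j(m)$ be the largest $j$ such that $\cH(o,m)$ meets $P_j$, and let $j(o)=0$. If $j(m)=j$, then
\begin{equation}\label{blocks}
P_1\cup\dots\cup P_{j-3}\subseteq\cH(o,m)\subseteq P_1\cup\dots\cup P_j,
\end{equation}
where $P_i=\emptyset$ for $i\le0$. Thus $m$ is determined by $j$ and the intersection of $\cH(o,m)$ with $Q_j=P_{j-2}\cup P_{j-1}\cup P_j$. This intersection is a union of three clusters, so it has at most $3t^{1/2D}$ members. At most $D$ hyperplanes cross pairwise. By Dilworth's theorem, $Q_j$ is a union of $D$ nested chains, and $\cH(o,m)$ meets each of them in an initial segment. The number $N_j$ of vertices $m$ in question with $j(m)=j$ therefore satisfies
\begin{equation}\label{nj}
N_j\le(1+|Q_j|)^D\quad\text{and}\quad N_j\le Ct^{1/2}.
\end{equation}
Let $j_0$ be maximal with $N_{j_0}\ne0$. By \eqref{blocks}, $\sum_{i\le j_0-3}|P_i|^{2D}\le t$. Use the first bound in \eqref{nj} for $j\le j_0-3$, and the second for the last three indices. We obtain $\sum_jN_j\le Ct$, which is \ref{a1}.

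For \ref{a3}, fix $x\in\Gamma$ and let $n=2|x|+5$. By \eqref{nj}, the $y$ with $j(m)<n$ or $j(m)>J-n$ contribute at most $C_xt^{1/2}=o(t)$. We show that the other $y$ contribute nothing.

If $j(m)\ge n$, then \eqref{blocks} provides $|x|+1$ disjoint pairs of strongly separated hyperplanes, each member of which separates $o$ from both $yo$ and $go$. Only $|x|$ hyperplanes separate $o$ from $xo$. Hence both members of one of the pairs separate $\{o,xo\}$ from $\{yo,go\}$. A hyperplane in $\cH(o,xo)\cap\cH(yo,go)$ would cross both, so this intersection is empty. Therefore
\[
d(xo,yo)-d(o,yo)=d(xo,go)-d(o,go),
\]
that is, $W(x,y,g)=W(e,y,g)$. If $j(m)\le J-n$, then the $P_i$ with $i>j(m)$ contain, in the same way, a strongly separated pair separating $\{o,yo\}$ from $\{go,gxo\}$. This gives $W(e,y,gx)=W(e,y,g)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cube}]
The first assertion follows from Proposition \ref{cubeadm} and Theorem \ref{main}. A sequence of vertices $q_n$ converges in the Roller compactification if and only if it eventually stays on one side of each hyperplane. For an edge $pp'$, the number $d(p,q_n)-d(p',q_n)=\pm1$ records the side of the dual hyperplane which contains $q_n$. Hence Roller convergence is equivalent to the convergence of $d(p,q_n)-d(o,q_n)$ for all vertices $p$. This proves the second assertion.
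\end{proof}

\begin{proof}[Proof of Corollary \ref{raag}]
Write the group as $\Gamma=\Gamma_1\times\dots\times\Gamma_n$, where the complement of the defining graph of each $\Gamma_i$ is connected. The center is trivial if and only if no factor is cyclic.

Suppose that this is the case. In the complement of the defining graph of $\Gamma_i$, choose a closed walk through all vertices, and let $f$ be the product of the corresponding generators. Crossing hyperplanes have distinct commuting labels. The hyperplanes crossed by the periodic path spelled by $f$ are therefore nested. If $h$ is one of them, a hyperplane crossing both $h$ and $fh$ would cross hyperplanes with every label, including its own. Thus $h$ and $fh$ are strongly separated, and Proposition \ref{cubeadm} applies to $\Gamma_i$. By Remark \ref{product}, the kernel $F(g)=\exp(-\sum_i\delta_i|g_i|)$ is admissible on $\Gamma$. Since all $\delta_i>0$, the preceding proof identifies the Martin compactification from Theorem \ref{main} with the Roller compactification.

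Conversely, let $\Gamma=\Gamma'\times\langle z\rangle$, and suppose that the Roller compactification is the Martin compactification of a symmetric random walk. If $u$ is a minimal harmonic function, then $x\mapsto u(zx)=u(xz)$ is harmonic and bounded by a multiple of $u$, hence proportional to $u$. Thus $z$ fixes all minimal boundary points, and so their last coordinate is $\pm\infty$. The walk converges almost surely to a minimal point. Its projection to $\langle z\rangle\cong\Z$ therefore tends to $+\infty$ or to $-\infty$. By symmetry, each of these events has probability $1/2$, which contradicts the Hewitt-Savage law.
\end{proof}

\section{Compactifications which are not Martin}\label{secnever}

\begin{prop}\label{obstruction}
Let $\bar\Gamma$ be a compactification of a countable group $\Gamma$, with metric $\dist$. Suppose that $z\in\Gamma$ commutes with a free subgroup $\Lambda$ of rank two, and that
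\[
\dist(w_nz^n,z^n)\to0
\]
for every sequence $w_n\in\Lambda$ of word length $|w_n|=o(n)$. Then there is no irreducible random walk on $\Gamma$ for which all $K(x,\cdot)$ extend continuously to $\bar\Gamma$.
\end{prop}

\begin{proof}
Suppose that $\mu$ is such a walk. We estimate $(G*G)(z^{2n})$ in two ways.

Recall that $G(g)G(h)\le G(e)G(gh)$ and $G\le G(e)$. By Fekete's lemma, $\frac1n\log G(z^n)$ has a finite limit. Hence $G(z^{2n})\ge e^{-Cn}$ and $G(z^{2n})=e^{o(n)}G(z^n)^2$. Since $\Gamma$ is not amenable, $\mu^{*j}\le Cq^j$ for some $q<1$ \cite{Da}. Splitting the series $G*G=\sum_j(j+1)\mu^{*j}$ at a large multiple of $n$, we get
\begin{equation}\label{upper}
(G*G)(z^{2n})\le CnG(z^{2n})=e^{o(n)}G(z^n)^2.
\end{equation}

Let $\Sigma$ consist of the two generators of $\Lambda$ and their inverses. For $s\in\Sigma$, set $\beta_s(g)=\log(G(sg)/G(g))$. By irreducibility, $\beta_s$ is bounded, so it extends continuously to $\bar\Gamma$. By the hypothesis and uniform continuity, there is $\ve>0$ such that, for all large $n$,
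\[
|\beta_s(wz^n)-\beta_s(z^n)|\le1/10\quad\text{for all $s\in\Sigma$ and $w\in\Lambda$ with $|w|\le\ve n$.}
\]
The choice $w=s^{-1}$ gives $|\beta_s(z^n)+\beta_{s^{-1}}(z^n)|\le1/10$. Building $w$ and $w^{-1}$ letter by letter, we obtain
\[
G(wz^n)G(w^{-1}z^n)\ge e^{-3|w|/10}G(z^n)^2\quad\text{for } |w|\le\ve n.
\]
The elements $y=wz^n$ are distinct, and $y^{-1}z^{2n}=w^{-1}z^n$. Summing over $|w|=\lfloor\ve n\rfloor$ gives
\[
(G*G)(z^{2n})\ge\big(3e^{-3/10}\big)^{\lfloor\ve n\rfloor}G(z^n)^2,
\]
which contradicts \eqref{upper}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{never}]
We verify the hypothesis of Proposition \ref{obstruction}. It suffices to show that $w_nz^no$ and $z^no$ have the same limit along any subsequence on which $z^no$ converges.

In case (2), $d(w_nz^no,z^no)=d(w_no,o)=o(n)$, whereas $d(o,z^no)\ge cn$. The claim follows from the convexity of the metric.

In case (1), choose disjoint one-holed tori $Y,Y'$ in the surface. Their boundaries are not isotopic, since the genus is at least three. Let $z$ be supported in $Y$ and pseudo-Anosov there, and let $\Lambda$ be a free group of rank two supported in $Y'$. Fix a pants decomposition containing $\partial Y$ and $\partial Y'$, and let $\mathbf d(\alpha)$ be the vector of Dehn-Thurston coordinates of a simple closed curve $\alpha$; see \cite{PH}. The length function $\len_o$ of the hyperbolic metric $o$ is comparable to $|\mathbf d|$, and is Lipschitz in these coordinates \cite{LuSt}.

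A mapping class supported in $Y$ changes only the coordinates belonging to $\partial Y$ and to the pants curve inside $Y$, and the change depends only on these coordinates. The same holds for $Y'$. Therefore
\[
\mathbf d(z^{-n}w_n^{-1}\alpha)-\mathbf d(z^{-n}\alpha)=\mathbf d(w_n^{-1}\alpha)-\mathbf d(\alpha).
\]
Since $\len_{go}(\alpha)=\len_o(g^{-1}\alpha)$, it follows that, for each $\alpha$,
\[
|\len_{w_nz^no}(\alpha)-\len_{z^no}(\alpha)|\le C_\alpha e^{C|w_n|}=e^{o(n)}.
\]
Convergence of $z^no$ in Thurston's compactification means that $\len_{z^no}/t_n$ has a non-zero pointwise limit, for suitable $t_n>0$. The $t_n$ grow at least exponentially, since the length of a non-peripheral curve in $Y$ does. Hence $\len_{w_nz^no}/t_n$ has the same limit.
\end{proof}

\begin{thebibliography}{DGGP}

\bibitem[An]{An}
A.\,Ancona, Positive harmonic functions and hyperbolicity.
\emph{Potential theory, surveys and problems}, 1--23, Lecture Notes in Math. 1344, Springer, 1988.

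\bibitem[BL]{BL}
W.\,Ballmann and F.\,Ledrappier, Discretization of positive harmonic functions on Riemannian manifolds and Martin boundary.
\emph{S\'emin. Congr.} {\bf 1}, 77--92, Soc. Math. France, 1996.

\bibitem[BNP]{BNP}
W.\,Ballmann, D.\,Nandi, and P.\,Polymerakis, Martin boundaries of diffusions and random walks on hyperbolic spaces.
Preprint, arXiv, 2024.

\bibitem[CS]{CS}
P.-E.\,Caprace and M.\,Sageev, Rank rigidity for CAT(0) cube complexes.
\emph{Geom. Funct. Anal.} {\bf 21} (2011), 851--891.

\bibitem[CNW]{CNW}
J.\,Chover, P.\,Ney, and S.\,Wainger, Functions of probability measures.
\emph{J. Analyse Math.} {\bf 26} (1973), 255--302.

\bibitem[CM]{CM}
C.\,Connell and R.\,Muchnik, Harmonicity of quasiconformal measures and Poisson boundaries of hyperbolic spaces.
\emph{Geom. Funct. Anal.} {\bf 17} (2007), 707--769.

\bibitem[Da]{Da}
M.\,M.\,Day, Convolutions, means, and spectra.
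\emph{Illinois J. Math.} {\bf 8} (1964), 100--111.

\bibitem[DGGP]{DGGP}
M.\,Dussaule, I.\,Gekhtman, V.\,Gerasimov, and L.\,Potyagailo, The Martin boundary of relatively hyperbolic groups with virtually abelian parabolic subgroups.
\emph{Enseign. Math.} {\bf 66} (2020), 341--382.

\bibitem[EM]{EM}
A.\,Eskin and C.\,McMullen, Mixing, counting, and equidistribution in Lie groups.
\emph{Duke Math. J.} {\bf 71} (1993), 181--209.

\bibitem[Fu1]{Fu1}
H.\,Furstenberg, A Poisson formula for semi-simple Lie groups.
\emph{Ann. of Math.} {\bf 77} (1963), 335--386.

\bibitem[Fu2]{Fu2}
H.\,Furstenberg, Random walks and discrete subgroups of Lie groups.
\emph{Advances in Probability and Related Topics} {\bf 1}, 1--63, Dekker, 1971.

\bibitem[Ge]{Ge}
A.\,Genevois, Contracting isometries of CAT(0) cube complexes and acylindrical hyperbolicity of diagram groups.
\emph{Algebr. Geom. Topol.} {\bf 20} (2020), 49--134.

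\bibitem[Go]{Go}
S.\,Gou\"ezel, Martin boundary of random walks with unbounded jumps in hyperbolic groups.
\emph{Ann. Probab.} {\bf 43} (2015), 2374--2404.

\bibitem[GJT]{GJT}
Y.\,Guivarc'h, L.\,Ji, and J.\,C.\,Taylor, \emph{Compactifications of symmetric spaces}.
Progr. Math. 156, Birkh\"auser, 1998.

\bibitem[He]{He}
S.\,Helgason, \emph{Groups and geometric analysis}.
Academic Press, 1984.

\bibitem[LuSt]{LuSt}
F.\,Luo and R.\,Stong, Lengths of simple loops on surfaces with hyperbolic metrics.
\emph{Geom. Topol.} {\bf 6} (2002), 495--521.

\bibitem[LS]{LS}
T.\,Lyons and D.\,Sullivan, Function theory, random paths and covering spaces.
\emph{J. Differential Geom.} {\bf 19} (1984), 299--323.

\bibitem[PH]{PH}
R.\,C.\,Penner and J.\,L.\,Harer, \emph{Combinatorics of train tracks}.
Ann. of Math. Stud. 125, Princeton Univ. Press, 1992.

\bibitem[Sa]{Sa}
I.\,Satake, On representations and compactifications of symmetric Riemannian spaces.
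\emph{Ann. of Math.} {\bf 71} (1960), 77--110.

\bibitem[Wo]{Wo}
W.\,Woess, \emph{Random walks on infinite graphs and groups}.
Cambridge Tracts in Math. 138, Cambridge Univ. Press, 2000.

\bibitem[Ya]{Ya}
W.\,Yang, Statistically convex-cocompact actions of groups with contracting elements.
\emph{Int. Math. Res. Not.} (2019), no.~23, 7259--7323.

\bibitem[Zi]{Zi}
R.\,J.\,Zimmer, \emph{Ergodic theory and semisimple groups}.
Monogr. Math. 81, Birkh\"auser, 1984.

\end{thebibliography}
\end{document}
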